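\documentclass[12pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\OP}{\mathbb{OP}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\hH}{\widehat{H}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ch}{ch}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\title{The Weak Blaschke Conjecture for All Zoll Manifolds}
\author{Claude}
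\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every Zoll manifold has the volume of its model symmetric space, with no assumption on its homeomorphism or homotopy type. As an application, every Zoll manifold with the cohomology ring of the Cayley plane is homotopy equivalent to the Cayley plane.
\end{abstract}

\section{Introduction}

By a \emph{Zoll manifold} we mean a connected Riemannian manifold $M$ of dimension $m\ge2$ whose geodesics are all simple closed curves of one length, which we normalize to be $2\pi$. The compact rank-one symmetric spaces (CROSSes) are examples. Bott and Samelson showed that $M$ shares its integral cohomology ring with a CROSS, called its \emph{model} or \emph{type}; see \cite[Chapter~7]{Be}.

In 1974 Weinstein \cite{We} discovered that
\[
   i(M):=\frac{\Vol(M)}{\Vol(S^m)}
\]
is always an integer. Its values on the models are listed in Table~\ref{tab}.

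\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.4}
\caption{Weinstein integers of the CROSSes}\label{tab}
\begin{tabular}{c|ccccc}
\hline
Model & $S^m$ & $\RP^m$ & $\CP^n$ & $\HP^n$ & $\OP^2$\\ \hline
$i$ & $1$ & $2^{m-1}$ & $\binom{2n-1}{n-1}$ & $\frac1{2n+1}\binom{4n-1}{2n-1}$ & $39$\\
\hline
\end{tabular}
\end{table}

\paragraph{Main Question.}
Does every Zoll manifold have the Weinstein integer of its model?

\medskip
The problem goes back to \cite{We} and \cite[Chapter~2]{Be}, and the expected positive answer is known as the \emph{weak Blaschke conjecture}. It is of interest for two reasons.
\begin{enumerate}
\item \textbf{Metric rigidity.} The case of spheres was one of the two ingredients in the proof that Wiedersehen manifolds are round. The Blaschke conjecture, of which a proof was recently announced in \cite{OAI}, assumes that the injectivity radius equals the diameter. General Zoll metrics need not satisfy this and need not be symmetric, so the volume is the first metric invariant that one can hope to determine.
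\item \textbf{Topology of Zoll manifolds.} It is an open question whether every Zoll manifold is diffeomorphic to a CROSS \cite{COS}. The cohomology rings of $\HP^n$ and $\OP^2$ do not even determine a homotopy type, as the manifolds of Eells and Kuiper show \cite{EK,KS}. The Weinstein integer is a cup product in the manifold of geodesics, and these cup products carry more information about $M$ than the Bott--Samelson theorem does.
\end{enumerate}

The types $S^m$ and $\RP^m$ were settled by Weinstein \cite{We} and Yang \cite{Y80}. Yang \cite{Y91} also treated Blaschke manifolds of type $\CP^n$. Reznikov \cite{R85a,R85b,R94} brought equivariant Morse theory on the loop space to the problem. His results cover Blaschke manifolds (see the survey \cite{McK}) and Zoll manifolds that are assumed to be \emph{homeomorphic} to a projective space (we quote this hypothesis from \cite[Section~3.3]{So}). For arbitrary Zoll manifolds, Cieliebak, Oancea and Shelukhin \cite[Theorem~3.4]{COS} recently showed that the unit cosphere bundle has the standard cohomology ring. The volume, however, depends on the quotient of that bundle by the geodesic flow.

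What remains is the case of an arbitrary manifold of type $\HP^n$ or $\OP^2$. Here no homotopy equivalence with the model is available, so the two loop spaces cannot be compared. We argue inside the loop space of $M$, in three steps.
\begin{enumerate}
\item The unstable directions of the prime geodesics describe the cohomology ring of the manifold of geodesics in terms of two integers $\lambda$ and $\mu$.
\item A homotopy fibre argument gives $\mu=\pm1$.
\item The doubly covered geodesics have isotropy group $\bZ/2$. In a twisted equivariant cohomology this produces relations that determine $\lambda$.
\end{enumerate}
The third step is the main point. It leads to a complete answer.

\begin{thm}\label{main}
Every Zoll manifold has the same Weinstein integer, and hence the same volume, as its model.
\end{thm}

The proof determines the integral cohomology ring of the manifold of geodesics (Theorem~\ref{ring}). From that ring we deduce the following refinement of the Bott--Samelson theorem.

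\begin{thm}\label{htpy}
Let $M$ be a Zoll manifold.
\begin{enumerate}[label=\textbf{(\roman*)}]
\item If $M$ is of type $\OP^2$, then $M$ is homotopy equivalent to $\OP^2$.
\item If $M$ is of type $\HP^n$, then the complement of a point in $M$ is homotopy equivalent to $\HP^{n-1}$.
\end{enumerate}
\end{thm}

We do not determine the homeomorphism type of $M$.

\section{Structure of the Loop Space}

In view of \cite{We,Y80}, we assume from now on that $M$ is of type $\CP^n$ or $\HP^n$ with $n\ge2$, or of type $\OP^2$. Then $M$ is simply connected and
\[
   H^*(M;\bZ)=\bZ[x]/(x^{n+1}),\qquad \deg x=a\in\{2,4,8\},\qquad m=an,
\]
with $n=2$ if $a=8$. Cohomology has rational coefficients unless others are indicated.

\subsection{The manifold of oriented geodesics}

The geodesic flow is a free action of the circle $T$ on the unit tangent bundle $UM$. Let $D=UM/T$, and let $\omega\in H^2(D;\bZ)$ be the Euler class of $UM\to D$. Both $UM$ and $D$ are simply connected. Weinstein's formula \cite{We} is
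\begin{equation}\label{weinstein}
   2\,i(M)=\bigl|\langle\omega^{m-1},[D]\rangle\bigr|.
\end{equation}
The following lemma is the usual comparison of two Gysin sequences; compare \cite[Section~2.C]{Be} and \cite[Proposition~3.1]{So}.

\begin{lem}\label{gysin}
\begin{enumerate}[label=\textbf{(\arabic*)}]
\item $H^*(D;\bZ)$ is torsion-free and lies in even degrees. Its Poincar\'e polynomial is $(1-t^m)(1-t^{m+a})/\bigl((1-t^2)(1-t^a)\bigr)$.
\item The map $\omega\colon H^j(D;\bZ)\to H^{j+2}(D;\bZ)$ is injective unless $j=m+ia-2$ with $1\le i\le n$. It is surjective for $j\ge m$.
\item Let $\alpha_0\in H^a(D;\bZ)$ pull back to $x$ on $UM$. Then $\bZ[\omega,\alpha_0]\to H^*(D;\bZ)$ is onto. In degrees below $m+a$ its kernel is generated by a single polynomial $R=(n+1)\alpha_0^n+\cdots$ of degree $m$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\chi(M)=n+1$, the even part of $H^*(UM;\bZ)$ is $\bZ[x]/(x^{n+1},(n+1)x^n)$. The odd part consists of one copy of $\bZ$ in each degree $m+ia-1$ with $1\le i\le n$. In the Gysin sequence of $UM\to D$, upward induction shows that $H^j(D;\bZ)=0$ for odd $j<m$, and downward induction shows the same for odd $j>m$. By Poincar\'e duality there is then no torsion. For even $j$ we are left with exact sequences of integral cohomology groups
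\[
   0\to H^{j+1}(UM)\to H^j(D)\xrightarrow{\ \omega\ }H^{j+2}(D)\to H^{j+2}(UM)\to0 .
\]
These give (1), (2), the surjectivity in (3), and the kernel up to degree $m$. Between degrees $m$ and $m+a-2$, multiplication by $\omega$ is bijective both on polynomials and on cohomology. This completes (3).
\end{proof}

\subsection{Critical manifolds}

We recall some standard Morse theory; see \cite{Wi,RW,MS}. The energy is a $T$-invariant Morse--Bott function on the free loop space of $M$. Its critical manifolds are the space $M$ of constant loops and the manifolds $C_k\cong UM$ of $k$-fold geodesics, on which $T$ acts through the $k$-th power of the geodesic flow. The negative bundle $N_k\to C_k$ has rank
\[
   (a-1)+(k-1)(m+a-2).
\]
It is orientable because $UM$ is simply connected.

Let $Y_k$ be the set of loops with energy less than that of $C_{k+1}$. Then $Y_0$ deformation retracts equivariantly onto $M$. Up to equivariant homotopy equivalence, $Y_k$ is obtained from $Y_{k-1}$ by attaching a small disc bundle of $N_k$ along its sphere bundle $S(N_k)$.

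The element $-1\in T$ fixes $C_2$ pointwise and splits $N_2$ into eigenbundles,
\begin{equation}\label{split}
   N_2=N_2^+\oplus N_2^- .
\end{equation}
Doubling of loops identifies $N_1$ with $N_2^+$, so $N_2^-$ has rank $m+a-2$.

\subsection{The sphere bundle \texorpdfstring{$Z$}{Z}}\label{sec:Z}

The bundle $N_1$ descends to a bundle $N\to D$ of rank $a-1$. Put
\[
   Z_1=S(N_1),\qquad Z_2=S(N_2^+),\qquad Z=Z_1/T=Z_2/T=S(N).
\]
The retraction of $Y_0$ deforms $Z_1\to Y_0$ equivariantly into the constant loops. The result is $T$-invariant, so it defines a map
\[
   f\colon Z\longrightarrow M .
\]
Evaluating loops at time $0$ shows that $Z_1\to Z\xrightarrow{f}M$ is homotopic to the bundle projection $Z_1\to UM\to M$. Doubling maps $Y_0$ into $Y_1$. Hence $Z_2\to Y_1$ is equivariantly homotopic to $Z_2\to Z\xrightarrow{f}M\subset Y_1$.

\section{Observations on \texorpdfstring{$D$}{D}}

\subsection{The homotopy fibre of \texorpdfstring{$f$}{f}}

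As $D$ has no odd cohomology, $H^*(Z;\bZ)$ is free over $H^*(D;\bZ)$ on $1$ and a class $\eta$ of degree $a-2$ with fibre integral $1$. A bar will denote the action of the fibrewise antipodal map. This map reverses the orientation of the fibres, so its invariant classes are those of $D$.

We write $x$ also for $f^*x$. On $Z_1$ this class is pulled back from $UM$, and therefore
\begin{equation}\label{xb}
   x=\alpha_0+b\,\omega\eta,\qquad b\in\bZ,
\end{equation}
with $\alpha_0$ as in Lemma~\ref{gysin}(3).

\begin{lem}\label{bnonzero}
The class $x\in H_T^a(M)$ does not extend to $H^a_T(Y_1)$. Consequently $b\ne0$.
\end{lem}

\begin{proof}
Since $H^a(Y_1,M)=H^1(UM)=0$, an extension would have image $\mathrm{ev}_0^*x$ in $H^a(Y_1)$. Take the family of loops parametrized by $S^{a-1}$ that is adjoint to a generator of $\pi_a(M)$. The $C_k$ with $k\ge2$ have index greater than $a-1$, so this family can be deformed into $Y_1$. Rotating it gives a map $T\times S^{a-1}\to Y_1$ on which $\mathrm{ev}_0^*x$ is nonzero. However, a class of degree $a$ that comes from equivariant cohomology vanishes on such a map. This proves the first claim. If $b=0$, then $f^*x$ extends over the disc bundle of $N_1$, and $x$ extends to $Y_1$ by the Mayer--Vietoris sequence.
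\end{proof}

\begin{lem}\label{fibre}
For every prime $p$, the ring $H^*(Z;\bF_p)/(x)$ vanishes in degree $m+a-2$.
\end{lem}

\begin{proof}
All coefficients are $\bF_p$. Let $\Phi$ be the homotopy fibre of $f$, and let $\Phi_1\to\Phi$ be the pullback of the circle bundle $Z_1\to Z$. By Section~\ref{sec:Z}, $\Phi_1$ is homotopy equivalent to a fibre of $Z_1\to M$, which is an $S^{a-2}$-bundle over $S^{m-1}$. Its even cohomology is spanned by $1$ and $\eta$, and its odd cohomology lies in degrees $m-1$ and $m+a-3$.

Both $1$ and $\eta$ come from $\Phi$, so the Gysin sequence shows that $\omega$ is injective on $H^{\mathrm{odd}}(\Phi)$. But $\omega$ is nilpotent, because it comes from $Z$. Hence $H^{\mathrm{odd}}(\Phi)=0$, and $H^*(\Phi)$ is generated by $\omega$ and $\eta$. The Leray--Hirsch theorem now gives $H^*(Z)/(x)=H^*(\Phi)$. The top nonzero group of this ring lies in $\ker\omega$. By the Gysin sequence, $\ker\omega$ is concentrated in degrees $m-2$ and $m+a-4$.
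\end{proof}

This is already enough for the complex type, for which we include the short argument; compare \cite{Y91,R94}. Put
\[
   h_j=x^j+x^{j-1}\bar x+\dots+\bar x^j .
\]

\begin{prop}\label{complex}
Let $a=2$, and regard $x,\bar x$ as classes on one component of $Z=D\sqcup D$. Then $H^*(D;\bZ)=\bZ[x,\bar x]/(h_n,x^{n+1})$ and $\omega=\pm(x-\bar x)$.
\end{prop}

\begin{proof}
Write $R$ as a polynomial in $x$ and $\omega$. By Lemma~\ref{fibre}, its $\omega^n$-coefficient is $\pm1$. Thus $\bZ[x,\omega]/(R,x^{n+1})$ is free of rank $n(n+1)$, and so it equals $H^*(D;\bZ)$. The other component of $Z$ gives the same statement for $\bar x=x\mp b\omega$.

It follows that $\bar x^{n+1}\equiv\pm x^{n+1}$ modulo $R$. Setting $\omega=0$ and using $n+1\ge3$, we see that the sign is $+$ and that $b\omega h_n$ is a constant multiple of $\omega R$. Since $b\neq0$, the coefficients of $x^n$ show that $h_n=R$. The coefficients of $\omega^n$ then show that $b=\pm1$.
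\end{proof}

\subsection{A quadratic relation}

For the rest of the paper $a$ is $4$ or $8$. Set
\[
   w=\omega^{a/2},\qquad \alpha=\tfrac12(x+\bar x),\qquad \xi=x-\bar x,\qquad e=\eta-\bar\eta .
\]
The class $e$ is anti-invariant and has fibre integral $2$. It is therefore the Euler class of the vertical tangent bundle of $Z\to D$, and $e^2$ is the top Pontryagin class of $N$.

The classes $\eta+\bar\eta$ and $\eta\bar\eta$ lie in $H^*(D;\bZ)$, in degrees where this ring is polynomial. Define integers $b_0,b_1,\lambda$ by the polynomial identities
\[
   b\omega(\eta+\bar\eta)=b_0w,\qquad b^2\omega^2\eta\bar\eta=w(b_1w-\lambda\alpha_0).
\]
By \eqref{xb} we have $\alpha=\alpha_0+\frac12b_0w$, $\xi=b\omega e$, and
\begin{equation}\label{quad}
   \xi^2=w(4\lambda\alpha+\mu w),\qquad\text{where }\mu=b_0^2-2\lambda b_0-4b_1 .
\end{equation}
Using $x=\alpha+\xi/2$, $\bar x=\alpha-\xi/2$ and \eqref{quad}, we regard $h_j$ as a polynomial in $\alpha$ and $w$. It has integer coefficients when written in $\alpha_0$ and $w$.

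\begin{prop}\label{level1}
We have $\mu=\pm1$, $b=\pm1$ and
\[
   H^*(D)=\bQ[\omega,\alpha]/(h_n,h_{n+1}).
\]
The subring $H^*(D;\bZ)$ is generated by $\omega$ and $\alpha+w/2$. Moreover, $\mu=-1$ if and only if $\lambda$ is odd.
\end{prop}

\begin{proof}
From $0=x^{n+1}-\bar x^{n+1}=b\omega e\,h_n$ we get $\omega h_n=0$. Lemma~\ref{gysin}(2) gives $h_n=0$ in $H^m(D)$, and comparing leading coefficients gives $R=h_n$. Also $h_{n+1}=\bar xh_n+x^{n+1}=0$.

Let $A$ be the quotient of $\bZ[\omega,\alpha_0,\eta]$ by $x$ and by the relation $\eta^2-(\eta+\bar\eta)\eta+\eta\bar\eta=0$. It is free over $\bZ[\omega]$ on $1,\eta$. In degrees below $m+a$ we have $H^*(Z;\bZ)/(x)=A/(\bar x^n)$. By Lemma~\ref{fibre}, the map $\bar x^n\colon A_{a-2}\to A_{m+a-2}$ between lattices of rank two has determinant $\pm1$.

In $A$, relation \eqref{quad} reads $\bar x^2=2\lambda w\bar x+\mu w^2$, and $\bar x=b_0w-2b\omega\eta$ is not a scalar. So multiplication by $\bar x$ has determinant $-\mu w^2$, and hence $\mu=\pm1$. As $b$ divides $b_0$ and $b_1$, it divides $\mu$, so $b=\pm1$. The formula for $\mu$ also shows that $b_0$ is odd and that $\mu\equiv1-2\lambda\pmod4$. This proves the last two assertions.

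Finally, at a common complex zero of $h_n$ and $h_{n+1}$ we have $x=\bar x=0$, hence $\alpha=0$ and $\mu w^2=0$. So $h_n,h_{n+1}$ is a regular sequence. The quotient by it has the Poincar\'e polynomial of $D$ and surjects onto $H^*(D)$.
\end{proof}

We orient $N$ so that $b=1$, that is, $\xi=\omega e$. Replacing $x$ by $-x$ changes the sign of $\lambda$. It remains to find $|\lambda|$.

\subsection{Doubly covered geodesics}

Let $u\in H^2(BT)$ be the generator, so that $H_T^*(C_k)=H^*(D)$ with $\omega=ku$. Introduce a variable $c$ of degree $a-2$, and put
\[
   \cA=\bQ[x,u,c]/(x^{n+1}),\qquad P=x+uc,\qquad \partial=\partial/\partial c .
\]
For $k=1,2$ define a ring homomorphism $\rho_k\colon\cA\to H^*(Z)[c_k]$ by
\begin{equation}\label{rho}
   x\mapsto\alpha+\tfrac12\omega e,\qquad u\mapsto\omega/k,\qquad c\mapsto c_k-\tfrac k2e .
\end{equation}
On the target, $\partial$ means $\partial/\partial c_k$. Write
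\[
   \rho_k(F)=\sigma_k(F)+\tfrac12e\,\delta_k(F),\qquad \sigma_k(F),\ \delta_k(F)\in H^*(D)[c_k].
\]
Then $\cR:=\ker\delta_1$ is a subring of $\cA$ that is stable under $\partial$. It contains $u$ and $P$, since $\rho_k(P)=\alpha+uc_k$.

The next proposition is the key to the paper. It applies the familiar localization principle, by which an Euler class factors on a fixed subbundle, in cohomology twisted by the transgression of $x$.

\begin{prop}\label{level2}
There are a class $\varepsilon\in H^{m+a-2}(D)$ and a linear map $\nu\colon\cR\to H^*(D)[c_2]$, lowering degrees by $m+2a-4$ and commuting with $\partial$, such that for all $F,G\in\cR$
\begin{align}
   \delta_2(F)&=\varepsilon\,\nu(F),\label{loc}\\
   \nu(FG)&=\sigma_2(F)\,\nu(G)+\sigma_2(G)\,\nu(F).\label{leib}
\end{align}
\end{prop}

\begin{proof}
\textbf{Step 1. Twisted cohomology.}
For a $T$-space $S$, let $A(S)$ be Sullivan's commutative cochain algebra of the Borel construction of $S$. In degrees $j\le a+1$ we have $H^j_T(Y_2,M)=H^{j-a+1}(D)$. Choose a cocycle $\theta\in A^{a-1}(Y_2)$ that vanishes on $M$ and generates $H_T^{a-1}(Y_2,M)$. Then $u\theta$ generates $H^{a+1}_T(Y_2,M)$. By Lemma~\ref{bnonzero} we can scale $\theta$ so that a cocycle representing $x$ on $M$ has an extension $\tilde x\in A(Y_2)$ with $d\tilde x=-u\theta$.

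For a $T$-map $S\to Y_2$ define
\[
   \hH(S)=H^*\bigl(A(S)[c],\ dc=\theta\bigr).
\]
This is a graded ring with a derivation $\partial$. The functor $\hH$ has Mayer--Vietoris sequences. Filtering by powers of $c$ shows that it turns isomorphisms in $H^*_T$ into isomorphisms. We have $\hH(M)=\cA$, and the cocycle $\tilde x+uc$ extends $P$ to $Y_2$.

\medskip\noindent
\textbf{Step 2. The maps $\rho_k$.}
On the disc bundle of $N_k$ we can write $\theta=d\beta_k$, since $H^{a-1}(D)=0$. With $c_k=c-\beta_k$, the twisted cohomology of this disc bundle is $H^*(D)[c_k]$, and $\hH(Z_k)=H^*(Z)[c_k]$.

The homotopy of Section~\ref{sec:Z} induces a ring homomorphism $\cA\to\hH(Z_k)$. It commutes with $\partial$, and it sends $F|_M$ to $F|_{Z_k}$ for every $F\in\hH(Y_{k-1})$. It acts on $x$ and $u$ as in \eqref{rho}. It sends $c$ to $c_k$ plus a class in $H^{a-2}(Z)=\bQ\,\omega^{a/2-1}\oplus\bQ\,e$. After changing $\beta_k$ by a cocycle, the image of $c$ is $c_k-\gamma e$ for some $\gamma\in\bQ$.

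The class $P$ extends over the disc bundle, so its image has no $e$-component. This forces $\gamma=k/2$, and the homomorphism is $\rho_k$. Since $\hH(Z_1)$ has no odd part, the Mayer--Vietoris sequence now identifies $\hH^{\mathrm{even}}(Y_1)$ with $\cR$.

\medskip\noindent
\textbf{Step 3. The map $\nu$.}
The bundle $N_2$ has odd rank $m+2a-3$. Hence $\hH(S(N_2))$ is free over $H^*(D)[c_2]$ on $1$ and the equivariant Euler class $e_2$ of the vertical tangent bundle, and $e_2^2\in H^*(D)$. Pull back $F\in\cR$ along the attaching map $S(N_2)\to Y_1$, and write the result as
\[
   F'+\tfrac12e_2\,\nu(F).
\]
By \eqref{split}, $e_2$ restricts on $Z_2$ to $e\,\varepsilon$, where $\varepsilon$ is the equivariant Euler class of $N_2^-$ for a suitable orientation. The restriction of $F$ to $Z_2$ is $\rho_2(F)$. Hence $F'=\sigma_2(F)$ and \eqref{loc} holds. Formula \eqref{leib} holds because pullback is multiplicative.
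\end{proof}

To compute with $\delta_k$ and $\sigma_k$, we associate to a polynomial $g(x)$ the expressions
\[
   \cD_wg=\frac{g(\alpha+\xi/2)-g(\alpha-\xi/2)}{\xi},\qquad
   \cS_wg=\frac{g(\alpha+\xi/2)+g(\alpha-\xi/2)}{2}.
\]
By \eqref{quad} they are polynomials in $\alpha$ and $w$. They are the divided difference and averaging operators of a quadratic lattice, as in the theory of Wilson polynomials. For example, $\cD_wx^{j+1}=h_j$.

Suppose that $F\in\cA$ is represented by a polynomial in $\bQ[x,u,c]$, written in the form $u^{-j}g(P,x,u)$. Then
\begin{equation}\label{rule}
   \delta_k(F)=k\,u^{1-j}\,\cD_wg,\qquad \sigma_k(F)=u^{-j}\,\cS_wg,\qquad w=(ku)^{a/2}.
\end{equation}
Here the operators act on $x$, while $P=\alpha+uc_k$ is held fixed. The right-hand sides are first computed as polynomials in $\alpha,u,c_k$ and only then mapped to cohomology.

\section{Main Result for the Types \texorpdfstring{$\HP^n$ and $\OP^2$}{HPn and OP2}}

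\subsection{The projective planes}

\begin{prop}\label{planes}
Let $n=2$ and $\kappa=2^{a/2}$. Then $\mu=-1$ and
\[
   \lambda^2=\frac{3(\kappa^2-4)}{4(\kappa+5)} .
\]
Thus $|\lambda|=1$ for the type $\HP^2$, and $|\lambda|=3$ for the type $\OP^2$.
\end{prop}

\begin{proof}
If $\mu=1$, extend scalars to $\bC$ and multiply $x,c,c_k,e$ by $\sqrt{-1}$. This preserves the form of \eqref{rho} and replaces $(\lambda,\mu)$ by $(\sqrt{-1}\lambda,-1)$. The formula to be proved would then say that $-\lambda^2>0$, which is impossible. So it suffices to prove the formula when $\mu=-1$ and $\lambda^2\in\bZ$. Put $q=3+4\lambda^2$, and note that $q\ne0$.

\medskip\noindent
\textbf{Step 1. Notation.}
Let $v=u^{a/2}$ and
\[
   \psi=-\frac{q}{12}v^2x^2+\frac\lambda6v^3x,\qquad
   \chi=\frac{2\lambda v^3x^2-v^4x}{30}.
\]
Since $x^3=0$ in $\cA$, the power $P^j$ is divisible by $u^{j-2}$. So $\cA$ contains
\begin{gather*}
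   y=\frac{P^3}{u},\qquad \Psi_1=\frac1{u^2}\Bigl(\frac{P^4}4-\psi\Bigr),\\
   \Psi_2=\frac1{u^3}\Bigl(\frac{P^5}{20}-P\psi+\chi\Bigr),\qquad
   \Xi=\frac1{u^3}\Bigl(\frac{P^2\psi}{2}-\frac{P^6}{24}\Bigr).
\end{gather*}
They satisfy $\partial\Psi_1=y$, $\partial\Psi_2=\Psi_1$ and $\partial\Xi=-P\Psi_1$.

In formulas for classes on $D$ we omit the powers of $u$, which can be recovered from the degree. Thus $w=1$ for $k=1$, and $w=\kappa$ for $k=2$. The relations in $H^*(D)$ are
\[
   h_2=3\alpha^2+\tfrac14\xi^2=3\alpha^2+\lambda w\alpha-\tfrac14w^2=0,\qquad
   h_3-4\alpha h_2=-8\alpha^3=0 .
\]
Each even-degree group $H^j(D)$ with $3a\le j\le4a-2$ is one-dimensional. It is detected by the functional
\begin{equation}\label{moments}
   \langle1\rangle=2q,\qquad\langle\alpha\rangle=2\lambda w,\qquad
   \langle\alpha^2\rangle=\tfrac12w^2,\qquad\langle\alpha^3\rangle=0,
\end{equation}
which annihilates $h_2$, $\alpha h_2$ and $\alpha^3$. In particular $\langle\alpha^2\xi^2\rangle=-w^4/2$.

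\medskip\noindent
\textbf{Step 2. The four classes lie in $\cR$.}
Representing $y$ by $(P^3-x^3)/u$, we get $\delta_k(y)=-kh_2=0$. Represent $P^4$ and $P^5$ by
\begin{gather*}
   6x^2(P-x)^2+4x(P-x)^3+(P-x)^4,\\
   10x^2(P-x)^3+5x(P-x)^4+(P-x)^5 .
\end{gather*}
At $P=\alpha$, the operator $\cD_w$ sends these to $2\alpha\xi^2$ and $2\alpha^2\xi^2-\frac32\xi^2h_2$. Also $\cD_w\psi=(\lambda-q\alpha)/6$ and $\cD_w\chi=(4\lambda\alpha-1)/30$. Since $\delta_k$ commutes with $\partial$, formula \eqref{rule} gives
\begin{align}
   \delta_k(\Psi_1)&=k\bigl(\tfrac12\alpha\xi^2-\cD_w\psi\bigr)
      =\tfrac k6\bigl(\lambda(w^3-1)-q(w^2-1)\alpha\bigr),\label{d1}\\
   \delta_k(\Psi_2)&=c_k\,\delta_k(\Psi_1)+kE,\qquad
   E=\tfrac1{10}\alpha^2\xi^2-\alpha\,\cD_w\psi+\cD_w\chi .\label{d2}
\end{align}
The multiples of $h_2$ discarded here carry a factor $w$, so they involve no negative power of $u$. The class $E$ has degree $4a-4$, and
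\begin{equation}\label{E}
\begin{split}
   \langle E\rangle&=-\frac{w^4}{20}+\frac{qw^2}{12}-\frac{\lambda^2w}{3}+\frac{4\lambda^2w-q}{15}\\
   &=(w-1)\Bigl(\frac{\lambda^2(5w+4)}{15}-\frac{(w+1)(w^2-4)}{20}\Bigr).
\end{split}
\end{equation}
Taking $w=1$ shows that $\Psi_1,\Psi_2\in\cR$. Then $\partial\delta_1(\Xi)=0$, so $\delta_1(\Xi)$ lies in $H^{5a-4}(D)=0$. Hence $\Xi\in\cR$ as well.

\medskip\noindent
\textbf{Step 3. Values of $\nu$.}
From now on $k=2$ and $w=\kappa$. For degree reasons $\nu$ kills $u$, $P$ and $y$, and $\nu(\Psi_1)$ is a constant. The classes $1,\alpha$ give a basis of $H^{3a-2}(D)$, so $\delta_2(\Psi_1)\ne0$ by \eqref{d1}. After rescaling $\nu$ and $\varepsilon$, we may therefore assume that $\nu(\Psi_1)=1$. Then $\nu(\Psi_2)=c_2+s$ for a scalar $s$.

By \eqref{loc} and \eqref{d2} we have $2E=s\,\delta_2(\Psi_1)$, so $\langle E\rangle=s\lambda q(\kappa-1)/3$. With \eqref{E} this becomes
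\begin{equation}\label{s}
   s\lambda q=\frac{\lambda^2(5\kappa+4)}5-\frac{3(\kappa+1)(\kappa^2-4)}{20}.
\end{equation}

The definitions of $\Psi_1$ and $\Psi_2$ show that $\psi,\chi\in\cR$, with $\nu(\psi)=-1$ and $\nu(\chi)=s-\alpha$. In $\cA$ we have $v\psi+5\lambda\chi=-\frac14v^3x^2$ and $\psi^2=\frac1{36}\lambda^2v^6x^2$. Hence $\psi^2/u^3\in\cR$ and
\[
   \nu(\psi^2/u^3)=\frac{\lambda^2}{36}\bigl(4-20\lambda s+20\lambda\alpha\bigr).
\]
This class has degree $4a-2$. By \eqref{moments} and \eqref{s},
\begin{equation}\label{psi2}
   \bigl\langle\nu(\psi^2/u^3)\bigr\rangle
   =\frac{\lambda^2}{36}\bigl(8q-40s\lambda q+40\lambda^2\kappa\bigr)
   =\frac{\lambda^2\kappa(\kappa^2+\kappa-4)}{6}.
\end{equation}

Now set $c_2=0$. From $u\Xi=\frac1{12}y^2-\frac12P^2\Psi_1$ we get $u\,\nu(\Xi)=-\frac12\alpha^2=\frac1{24}\xi^2$. Multiplication by $u$ is injective on $H^{2a-2}(D)$, so in our notation $\nu(\Xi)=\xi^2/24$.

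\medskip\noindent
\textbf{Step 4. The square of $\Psi_1$.}
Expanding both sides verifies the identity
\[
   u\Psi_1^2=\tfrac18Py\Psi_1-\tfrac34P^2\Xi+\psi^2/u^3 .
\]
At $c_2=0$ we have $\sigma_2(P)=\alpha$ and $\sigma_2(y)=-\frac34\alpha\xi^2$. Since $u\Psi_1=\frac14Py-\psi/u$, we also have $\sigma_2(u\Psi_1)=-\frac3{16}\alpha^2\xi^2-\cS_w\psi$. Here $\cS_w\psi=(q\alpha^2+\lambda\alpha)/6$ modulo $h_2$. Applying $\nu$ to the identity and using \eqref{leib}, we find
\[
   -\tfrac38\alpha^2\xi^2-2\,\cS_w\psi=-\tfrac3{32}\alpha^2\xi^2-\tfrac1{32}\alpha^2\xi^2+\nu(\psi^2/u^3).
\]
By \eqref{moments} and \eqref{psi2}, this means
\[
   \frac{\kappa^4}8-\frac{q\kappa^2}6-\frac{2\lambda^2\kappa}3=\frac{\lambda^2\kappa(\kappa^2+\kappa-4)}6 .
\]
Substituting $q=3+4\lambda^2$ gives $(\kappa^2-4)/8=\lambda^2(\kappa+5)/6$, as claimed.
\end{proof}

\subsection{The type \texorpdfstring{$\HP^n$ with $n\ge3$}{HPn with n at least 3}}

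\begin{prop}\label{higher}
If $a=4$ and $n\ge3$, then $|\lambda|=1$ and $\mu=-1$.
\end{prop}

\begin{proof}
We derive a polynomial equation for $\lambda$ and then show that no prime divides $\lambda$. The value of $\mu$ then follows from Proposition~\ref{level1}.

\medskip\noindent
\textbf{Step 1. A summation operator.}
As polynomials in $x$ and $\alpha$, the operator $\cD_w$ lowers degrees by exactly one. So for each polynomial $g$ there is a unique polynomial $I_wg$ without constant term such that $\cD_wI_wg=\cS_wg$. It depends polynomially on $w,\lambda,\mu$. Put
\[
   G=\frac{\lambda^2+\mu}4,\qquad \Theta=(\lambda x+Gw)\frac{d^2}{dx^2}+\frac\lambda2\frac d{dx},\qquad
   t\coth t=\sum_{j\ge0}\beta_jt^{2j}.
\]
We claim that, up to an additive constant,
\begin{equation}\label{EM}
   I_wg=\sum_{j\ge0}\beta_j(w\Theta)^j\!\int\! g\,dx-\frac{\lambda w}2\,g .
\end{equation}

It suffices to check this for $\lambda\ne0$. Recall that $w=\omega^2$, and substitute $x=\lambda z^2-Gw/\lambda$. The values of $x$ at $z\pm\omega/2$ satisfy \eqref{quad} with $\xi=2\lambda\omega z$. Let $\tau=\frac\omega2\frac d{dz}$, so that $\tau^2=w\Theta$. The defining equation becomes $\sinh(\tau)I_wg=\lambda\omega z\cosh(\tau)g$. The right side of \eqref{EM} solves this equation, because $\tau\int g\,dx=\lambda\omega zg$ and $\cosh(\tau)(zg)=z\cosh(\tau)g+\frac\omega2\sinh(\tau)g$.

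Let $X_r=x^r/r!$ and write $I_wX_r=\sum_{i=0}^rA_i(r)\,w^iX_{r+1-i}$. We have
\[
   \Theta X_r=\lambda(r-\tfrac12)X_{r-1}+GwX_{r-2}.
\]
So the $j$-th term of \eqref{EM} contributes to $A_i(r)$ only if $i/2\le j\le i$, and its contribution is an integer multiple of
\begin{equation}\label{shape}
   \beta_j\,(\lambda/2)^{2j-i}\,G^{\,i-j}.
\end{equation}
The numbers $\beta_1,\dots,\beta_5$ are $\frac13,-\frac1{45},\frac2{945},-\frac1{4725},\frac2{93555}$. Writing dots for the contributions with $j\ge3$, we obtain
\begin{equation}\label{A}
\begin{gathered}
   A_0=1,\qquad A_1=\frac{\lambda(r-1)}3,\qquad A_2=\frac G3-\frac{\lambda^2(4r^2-1)}{180},\\
   A_3=-\frac{\lambda G(2r-1)}{45}+\cdots,\qquad A_4=-\frac{G^2}{45}+\cdots .
\end{gathered}
\end{equation}

\medskip\noindent
\textbf{Step 2. A determinant.}
Let $r=n+1\ge4$. Put $I=I_{u^2}$, $I'=I_{4u^2}$, $\varphi=X_r$, $\psi=I\varphi$ and $\chi=I\psi$. Define
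\begin{align*}
   \Psi_1&=u^{-2}\bigl(\psi(P)-\psi(x)-(P-x)\varphi(x)\bigr),\\
   \Psi_2&=u^{-3}\bigl(\chi(P)-\chi(x)-(P-x)\psi(x)-\tfrac12(P-x)^2\varphi(x)\bigr).
\end{align*}
Modulo $u^2$ the operator $I$ is integration. Since $P-x=uc$, Taylor's formula shows that $\Psi_1$ and $\Psi_2$ are polynomials in $x,u,c$. At $P=\alpha+uc_k$ we have
\begin{align*}
   \cD_w\bigl((P-x)g\bigr)&=uc_k\,\cD_wg-\cS_wg,\\
   \cD_w\bigl((P-x)^2g\bigr)&=u^2\bigl(c_k^2+\tfrac14k^2e^2\bigr)\cD_wg-2uc_k\,\cS_wg .
\end{align*}
Since $\cD_w\varphi=h_n/r!$ vanishes in cohomology, \eqref{rule} gives
\[
   \delta_k(\Psi_1)=\frac ku\,\cD_w(I_w-I)\varphi,\qquad
   \delta_k(\Psi_2)=\frac k{u^2}\,\cD_w(I_w-I)\psi+c_k\,\delta_k(\Psi_1).
\]
In particular $\Psi_1,\Psi_2\in\cR$. By \eqref{loc}, the classes $u\,\delta_2(\Psi_1)$ and $\delta_2(\Psi_2)|_{c_2=0}$ both lie in $\varepsilon H^2(D)=\bQ\,\varepsilon\omega$. They are therefore linearly dependent in $H^{m+4}(D)$.

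Set $u=1$ and $w=4$. The relations in degree $m+4$ are spanned by $h_n$, $h_{n+1}$ and $h_{n+1}-\alpha h_n=\cS_wx^r$. Up to constants, these are the images under $\cD_w$ of $X_r$, $X_{r+1}$ and $I'\varphi$. Hence $I\varphi$, $I'\varphi$ and $(I-I')\psi$ are linearly dependent modulo $1,X_r,X_{r+1}$. Their coefficients at $X_{r-1},X_{r-2},X_{r-3}$ are
\[
   (A_2,A_3,A_4),\qquad 16\,(A_2,4A_3,16A_4),\qquad(B_3,B_4,B_5),
\]
where $A_i=A_i(r)$ and
\[
   B_l=\sum_{i+j=l}(1-4^i)\,A_i(r+1-j)\,A_j(r).
\]
The determinant of these three rows vanishes, that is,
\begin{equation}\label{det}
   4B_3A_3A_4-5B_4A_2A_4+B_5A_2A_3=0 .
\end{equation}
By \eqref{A}, the $G^2$-term of $B_4$ is $\bigl(-\frac{15}9+\frac{255}{45}\bigr)G^2=4G^2$.

\medskip\noindent
\textbf{Step 3. No prime $p\ge7$ divides $\lambda$.}
Suppose that $p\mid\lambda$. Then $G$ is a $p$-adic unit, because $\mu=\pm1$. For $j\le5$ the denominator of $\beta_j$ contains $p$ at most once, and only if $j\ge3$. By \eqref{shape}, the numbers $A_0,\dots,A_5$ are $p$-integral at every argument. Modulo $p$ they satisfy
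\[
   A_1\equiv A_3\equiv0,\qquad A_2\equiv G/3,\qquad A_4\equiv-G^2/45 .
\]
Hence $B_4\equiv4G^2$, and the left side of \eqref{det} is congruent to $4G^5/27\not\equiv0$. This is a contradiction. In particular $\lambda\ne0$.

\medskip\noindent
\textbf{Step 4. The integer $\lambda$ is odd.}
Suppose that $\lambda$ is even, so that $G$ has $2$-adic valuation $-2$. The numbers $\beta_1,\dots,\beta_5$ are $2$-integral, and $\beta_3$ is even. By \eqref{shape} and \eqref{A}, at every argument $A_1$ is $2$-integral, and $A_2$ and $A_4$ have valuations exactly $-2$ and $-4$. Moreover $A_3$ and $A_4+G^2/45$ have valuation at least $-1$, and $A_5$ has valuation at least $-3$. It follows that $B_3$ and $B_5$ have valuations at least $-2$ and $-4$.

The $G$-linear term of $A_2(r-1)A_2(r)$ contains the sum of two odd integers as a factor, so its valuation is at least $-1$. Therefore $B_4-4G^2$ has valuation at least $-1$, and $B_4$ has valuation exactly $-2$. The middle term of \eqref{det} now has valuation $-8$, while the outer terms have valuations at least $-5$ and $-7$. This is impossible.

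\medskip\noindent
\textbf{Step 5. Neither $3$ nor $5$ divides $\lambda$.}
Suppose that $p\in\{3,5\}$ divides $\lambda$, and put $d=(p-1)/2$. In $H^*(M;\bF_p)$ the Steenrod power satisfies $\cP^1x=\gamma x^{d+1}$ for some $\gamma$. Apply $\cP^1$ to $x-\bar x=\omega e$, and use $e^2\equiv\mu\omega^2$. The coefficient of $e$ gives
\[
   \gamma\,\omega h_d=(1+\mu^d)\,\omega^p\qquad\text{in }H^{2p}(D;\bF_p).
\]
There are no relations in this degree, since $2p<m$. As $h_d=(d+1)\alpha^d+\cdots$, we conclude that $\gamma=0$. For $p=5$ this leaves $2\omega^5=0$, which is false. For $p=3$ it contradicts $\cP^1\cP^1x=2x^3\ne0$.
\end{proof}

\subsection{The cohomology ring and the volume}

Propositions~\ref{level1}, \ref{planes} and~\ref{higher} combine to give the following description.

\begin{thm}\label{ring}
Let $M$ be of type $\HP^n$ with $n\ge2$, or of type $\OP^2$. For a suitable sign of $x$, the ring $H^*(D;\bZ)$ is the subring of $\bQ[\omega,\alpha]/(h_n,h_{n+1})$ generated by $\omega$ and $\alpha+w/2$, where the $h_j$ are formed with
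\[
   \xi^2=
   \begin{cases}
      \omega^2(4\alpha-\omega^2)&\text{for the type }\HP^n,\\
      \omega^4(12\alpha-\omega^4)&\text{for the type }\OP^2 .
   \end{cases}
\]
\end{thm}

\begin{proof}[Proof of Theorem~\ref{main}]
The types $S^m$ and $\RP^m$ are covered by \cite{We,Y80}. For the other types, Proposition~\ref{complex} and Theorem~\ref{ring} show that the graded ring $H^*(D;\bZ)$, together with the class $\pm\omega$, depends only on the type of $M$. By \eqref{weinstein}, so does $i(M)$. The model is itself a Zoll manifold of that type, and the theorem follows.
\end{proof}

\section{The Homotopy Type}

We normalize $x$ as in Theorem~\ref{ring}.

\begin{proof}[Proof of Theorem~\ref{htpy}(ii)]
We may assume that $n\ge2$. The complement $M_0$ of a point has the homotopy type of a complex with one cell in each of the dimensions $0,4,\dots,4n-4$, and it carries a unit vector field. Pull back $N$ along $M_0\to UM\to D$. Since $p_1(N)=e^2=4\alpha-\omega^2$, we obtain an oriented bundle of rank three with $p_1=4x$. It lifts to an $SU(2)$-bundle with $c_2=-x$. The classifying map can be deformed into $\HP^{n-1}$. It then induces an isomorphism in integral cohomology, so it is a homotopy equivalence.
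\end{proof}

\begin{proof}[Proof of Theorem~\ref{htpy}(i)]
\textbf{Step 1. Reduction to a congruence.}
This step is classical; compare \cite{EK,KS}. The manifold $M$ is homotopy equivalent to the Thom space of the normal bundle of an embedded $S^8$ that generates $H_8(M;\bZ)$. By Bott's integrality theorem, $p_2(M)=6\ell x$ with $\ell\in\bZ$. The $K$-theory Thom class $X$ and the Steenrod power modulo $5$ satisfy
\begin{equation}\label{thom}
   \ch X=x+\frac{\ell}{240}\,x^2,\qquad \cP^1x=-2p_2(M)\,x=-12\ell x^2 .
\end{equation}

The top cell of $M$ is attached by an element of $\pi_{15}(S^8)$ of Hopf invariant one. Such an element is determined by its stable class in $\pi_7^s=\bZ/240$, because the kernel of stabilization is generated by the Whitehead square. The stable class is detected by Adams' $e$-invariant, which is $\ell/240$ modulo $\bZ$ \cite{Ad}. It therefore suffices to prove that $\ell\equiv-1\pmod{240}$, since the same congruence then holds for $\OP^2$ itself.

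Orient $M$ by $x^2$. The signature theorem gives $381p_4-19p_2^2=14175$. As $M$ is spin, the number
\[
   \widehat A[M]=\frac{13p_2^2-12p_4}{29030400}=\frac{\ell^2-1}{2^9\cdot127}
\]
is an integer. Hence $\ell\equiv\pm1\pmod{16}$. So we only need $\ell\equiv-1$ modulo $5$ and modulo $12$.

\medskip\noindent
\textbf{Step 2. The congruence modulo $5$.}
Put $\gamma=-12\ell$. By \eqref{thom} and $h_2=0$, we have $\cP^1\xi=2\gamma\alpha\xi$ and $\cP^1\alpha=-2\gamma\alpha^2$. Also $\cP^1w=4w^2$. Applying $\cP^1$ to $\xi^2=12w\alpha-w^2$ gives
\[
   4\gamma\alpha\xi^2=48w^2\alpha-24\gamma w\alpha^2-8w^3\qquad\text{in }H^{24}(D;\bF_5).
\]
By Theorem~\ref{main} and \eqref{moments}, the classes $w^3$, $w^2\alpha$, $w\alpha^2$, multiplied by $\omega^3$, evaluate on $\pm[D]$ to $78$, $6$, $\frac12$. So the equation reads $0\equiv288-12\gamma-624\pmod5$. Thus $\gamma\equiv2$ and $\ell\equiv-1\pmod5$.

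\medskip\noindent
\textbf{Step 3. A class in $K(D)$.}
Let $L\to D$ be the line bundle with $c_1(L)=\omega$, and put $V=N\oplus L$. Since $D$ has no odd cohomology, $K(D)$ is torsion-free and $N$ has a spin$^c$ structure, say with characteristic class $j\omega$. Let $\pi_!\colon K(Z)\to K(D)$ be the associated pushforward. The fibre integrals of $x$ and $x^2$ are $\omega$ and $2\alpha\omega$. The Riemann--Roch theorem of Atiyah and Hirzebruch \cite{AH} therefore gives $\pi_!(1)=0$ and
\[
   \ch\pi_!(f^*X)=\pm\exp(j\omega/2)\,\widehat A(N)\,\omega\Bigl(1+\frac{\ell\alpha}{120}\Bigr).
\]
On $Z_1$ the class $f^*X$ is pulled back from $UM$. Hence $\pi_!(f^*X)$ vanishes on $UM$, and by the Gysin sequence it equals $\pm(L-1)W$ for some $W\in K(D)$. By Lemma~\ref{gysin}(2), in degrees at most $12$,
\[
   \ch W=\exp\bigl((j-1)\omega/2\bigr)\,\widehat A(V)\Bigl(1+\frac{\ell\alpha}{120}\Bigr).
\]
The lowest nonzero term of a Chern character is integral. Applied to $W-1$, this shows that $j$ is odd, so we can remove the exponential by multiplying $W$ by a power of $L$. Applied again, it shows that $p_1(V)=24k_1\omega^2$ with $k_1\in\bZ$.

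\medskip\noindent
\textbf{Step 4. The congruence modulo $12$.}
Through degree $12$, the Chern character of a class in $K(D)$ has the form $C_0(\omega)+C_1(\omega)\alpha$, with $C_1$ defined modulo $\omega^3$. We claim that $C_1$ is an integer polynomial in $(\exp\omega-1)/2$.

In this range $K(D)$ is spanned over $\bZ[L]$ by $1$ and a class $Q$ with $\ch Q=\alpha_0+\cdots$. By the Leray--Hirsch theorem in $K$-theory, the sum of $f^*X$ and its antipodal image comes from $K(D)$. This sum has $C_1=2$, so its coefficient at $Q$ is $2+(L-1)g(L)$ for an integer polynomial $g$. Thus $C_1(Q)$ is the inverse of $1+\frac12(\exp\omega-1)g(\exp\omega)$, and the claim follows. In particular, if $C_1=k_2+k_3\omega^2$ has no linear term, then $k_2\in\bZ$ and $4k_3\in\bZ$.

Let $\lambda'$ be the coefficient of $\alpha$ in $p_2(V)$. Since $p_3(N)=e^2=\omega^2(12\alpha-w)$, the coefficient of $\omega^2\alpha$ in $p_3(V)=p_3(N)+\omega^2p_2(N)$ is $12+\lambda'$. From
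\[
   \log\widehat A=-\frac{p_1}{24}+\frac{p_1^2-2p_2}{2880}-\frac{p_1^3-3p_1p_2+3p_3}{181440}+\cdots
\]
we obtain
\[
   C_1(W)=(1-k_1\omega^2)\Bigl(\frac{12\ell-\lambda'}{1440}-\frac{12+\lambda'-24k_1\lambda'}{60480}\,\omega^2\Bigr).
\]
The claim now gives
\[
   \lambda'\equiv12\ell\pmod{1440},\qquad 12+\lambda'-24k_1\lambda'\equiv0\pmod{15120}.
\]
Both moduli are divisible by $144$, and so is $24\lambda'$. Hence $12+12\ell\equiv0\pmod{144}$, that is, $\ell\equiv-1\pmod{12}$. This completes the proof.
\end{proof}

\end{document}
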